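\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\msc}{\mu_{sc}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\allowdisplaybreaks[3]

\title{Almost sure spin glass order in the quantum Heisenberg spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1980, Bray and Moore predicted that the mean-field quantum Heisenberg spin glass freezes at a positive temperature for every value of the spin. We prove this prediction. For spin $\frac12$ we obtain spin glass order at all temperatures $0<T\le 0.1$, the numerically observed transition being at $T\approx 0.14$. The main step is an infrared bound for the eigenmodes of the coupling matrix, which would hold in any paramagnetic state and is incompatible with two sum rules at low temperature. Concentration of measure, used as in work of Buzinski and Meckes, then shows that the Edwards--Anderson order parameter of an individual sample is almost surely positive at low temperature and almost surely zero at high temperature.
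\end{abstract}

\maketitle

\section{Introduction and statements of results}

In \cite{BM}, Bray and Moore studied the following quantum version of the Sherrington--Kirkpatrick model. Fix $S\in\{\frac12,1,\frac32,\dots\}$, put $\hbar:=\sqrt{3/(S(S+1))}\le 2$, and let $\sigma^1,\sigma^2,\sigma^3$ be $\hbar$ times the usual spin-$S$ matrices, so that
\[\sum_{a=1}^3(\sigma^a)^2=3,\qquad [\sigma^a,\sigma^b]=i\hbar\sum_c\epsilon_{abc}\sigma^c.\]
For $S=\frac12$ these are the Pauli matrices. Write $\sigma^a_j$ for $\sigma^a$ acting on the $j$th factor of $(\C^{2S+1})^{\otimes n}$. Let $\{g_{ij}\}_{i<j}$ be independent standard Gaussian variables, let $J$ be the symmetric $n\times n$ matrix with zero diagonal and $J_{ij}=g_{ij}/\sqrt n$, and set
\begin{equation}\label{E:H}
H:=-\sum_{i<j}J_{ij}\,\sigma_i\cdot\sigma_j,\qquad \sigma_i\cdot\sigma_j:=\sum_{a=1}^3\sigma_i^a\sigma_j^a.
\end{equation}
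The Gibbs state is $\langle A\rangle:=\Tr(\rho A)$, where $\rho:=e^{-\beta H}/Z$ and $Z:=\Tr e^{-\beta H}$. In the physics literature the spins are not rescaled, and the temperature is then $T=S(S+1)/(3\beta)$.

The basic question is whether the spins freeze at low temperature, or whether quantum fluctuations keep them disordered. Using the replica method, Bray and Moore argued that they freeze for every $S$. Sachdev and Ye \cite{SY} later found that an $SU(M)$ version of the model can instead remain a spin liquid down to zero temperature when $M\to\infty$; this solution is the origin of the SYK model. For $SU(2)$ and $S=\frac12$, numerical work \cite{GR,SWGS,KMGP} supports freezing, with a transition near $T=0.14$.

Rigorous results on spin glass order concern models whose interaction terms commute. For the classical model they go back to Aizenman, Lebowitz and Ruelle \cite{ALR}. Leschke, Manai, Ruder and Warzel \cite{LMRW} showed that the order survives a weak transverse field, and Manai and Warzel \cite{MW} proved a Parisi formula for transverse field models, while pointing out how little is known for the Heisenberg interaction. With non-commuting interactions, there are results on universality \cite{Cra}, on the optimal energy of product states \cite{AGK,Bha}, and on the free energy of the SYK model \cite{He}. We know of no earlier proof of spin glass order in \eqref{E:H}, for any $S$.

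Our aim is to give such a proof, for individual samples as well as on average. Take two copies of the system with the same couplings, and define their overlap and their coupled pressure by
\[R:=\frac1n\sum_{j=1}^n\sum_{a=1}^3\sigma_j^a\otimes\sigma_j^a,\qquad
p_n(\varepsilon):=\frac1n\log\Tr e^{-\beta(H\otimes 1+1\otimes H)+\varepsilon nR}.\]
Then $\langle R\rangle_\varepsilon:=p_n'(\varepsilon)$ is the mean overlap in the coupled Gibbs state. It is nondecreasing in $\varepsilon$, and rotation invariance gives $\langle R\rangle_0=0$. The Edwards--Anderson order parameter is the overlap that remains when first $n\to\infty$ and then $\varepsilon\downarrow0$ (cf.\ \cite{vEG}).

\begin{thm}\label{T:main}
Let $S$ be arbitrary, and suppose that $\beta\ge\frac52$ or that $\frac1\beta+\frac{8\hbar}{3\pi}<1$. There are positive constants $c$, $C$ and $n_0$, depending on $\beta$ and $S$, such that
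\begin{enumerate}[label=(\alph*)]
\item $\E\langle\sigma_1\cdot\sigma_2\rangle^2\ge c$ for $n\ge n_0$;
\item $\P\big[\langle R\rangle_\varepsilon\le c\big]\le Ce^{-cn\varepsilon^2}$ for $n\ge n_0$ and $\varepsilon>0$;
\item almost surely, for all large $n$,
\[\langle R\rangle_\varepsilon\ge c\quad\text{for every }\varepsilon\ge C\sqrt{\frac{\log n}{n}}.\]
\end{enumerate}
\end{thm}

For $S=\frac12$ the condition $\beta\ge\frac52$ reads $T\le\frac1{10}$. As $S\to\infty$, the second condition approaches $\beta>1$, which is the predicted glass phase of the classical model. The next result shows that the order is absent at high temperature, so that there is a phase transition.

\begin{thm}\label{T:high}
There are universal constants $\beta_0,C>0$ such that if $\beta\le\beta_0$, then $\E\langle\sigma_1\cdot\sigma_2\rangle^2\le Cn^{-1/4}$, and almost surely $\limsup_n\langle R\rangle_\varepsilon\le C\varepsilon$ for all $\varepsilon>0$.
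\end{thm}

Our use of concentration follows the paper \cite{BuM} of Buzinski and Meckes on the spectral measure of a quantum spin glass. They use orthogonality of spin operators to bound the dependence of spectral quantities on the couplings, and Gaussian concentration to pass from the ensemble to a single sample. Their orthogonality is with respect to the trace, that is, at $\beta=0$. If part (a) of Theorem \ref{T:main} fails, then distinct spins are asymptotically orthogonal in the Gibbs state too, and this again controls the dependence on the couplings. The control is precise enough to give an infrared bound, with the eigenvectors of $J$ in the role of plane waves and with no use of reflection positivity. From there we follow the strategy of Dyson, Lieb and Simon \cite{DLS} for lattice magnets, adding an energy sum rule as Kennedy, Lieb and Shastry did \cite{KLS}.

Section \ref{S:ibp} turns orthogonality into an integration by parts formula. Section \ref{S:comm} uses it to show that distinct spins asymptotically commute at all times, and Section \ref{S:ir} deduces the infrared bound. Part (a) of Theorem \ref{T:main} is proved in Section \ref{S:sum}, and parts (b) and (c) in Section \ref{S:conc}. Theorem \ref{T:high} is proved in Section \ref{S:high}. Concentration of measure enters in each of these last three steps. Section \ref{S:remarks} lists some questions left open.

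\subsection*{Notation and conventions}
Constants $C,c$ may vary from line to line and never depend on $n$. For an edge $e=\{i,j\}$ put $h_e:=\sigma_i\cdot\sigma_j$. In operator norm, $\|\sigma^a\|\le\sqrt3$ and $\|h_e\|\le3$. Let
\[G_{ij}:=\langle\sigma_i\cdot\sigma_j\rangle,\qquad q_n:=\frac1{n^2}\sum_{i,j}G_{ij}^2.\]
The matrix $G$ is positive semidefinite, $G_{ii}=3$, and $\langle\sigma_i^a\sigma_j^b\rangle=\delta_{ab}G_{ij}/3$ by rotation invariance. Also $\E q_n=(1-\frac1n)\E G_{12}^2+\frac9n$. For fixed $\beta$ and $S$, a sequence of sizes $n\to\infty$ is called \emph{paramagnetic} if $\E q_n\to0$ along it. \emph{In Sections \ref{S:ibp}--\ref{S:sum}, all limits in $n$ are along a paramagnetic sequence.}

Put $\delta(A):=[H,A]$ and $A(z):=e^{z\delta}A=e^{zH}Ae^{-zH}$ for $z\in\C$. Let $\varphi:=\E\langle\cdot\rangle$, and give random operators the inner product $\langle A,A'\rangle_\varphi:=\varphi(A^*A')$, for which $\delta$ is self-adjoint. Cyclicity of the trace gives
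\begin{equation}\label{E:kms}
\varphi(AA')=\varphi\big(A'A(-\beta)\big),
\end{equation}
\begin{equation}\label{E:ideal}
\|AA'\|_\varphi\le\|A\|_\infty\|A'\|_\varphi,\qquad\|AA'\|_\varphi\le\|A\|_\varphi\|A'(\beta/2)\|_\infty,
\end{equation}
where $\|\cdot\|_\infty$ is the essential supremum of the operator norm. The law of the model is invariant under permutations of the sites; we refer to this as exchangeability.

Gaussian concentration \cite{Led} is the statement that if $F$ is an $L$-Lipschitz function of a standard Gaussian vector, then
\begin{equation}\label{E:gauss}
\P\big[|F-\E F|>t\big]\le2e^{-t^2/2L^2}.
\end{equation}
Finally, let $d\msc:=\frac1{2\pi}\sqrt{4-\lambda^2}\,d\lambda$ on $[-2,2]$. We use the standard facts (see \cite{AGZ}) that for each fixed $k$,
\begin{equation}\label{E:wigner}
\E\Tr J^k=n\int\lambda^k\,d\msc+O(1),\qquad\E\|J\|^k\to2^k.
\end{equation}

\section{Orthogonality and integration by parts}\label{S:ibp}

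Derivatives in the couplings are expressed by the Duhamel functions
\[(A_0;A_1,\dots,A_r):=\int_{[0,\beta]^r}\big\langle\mathcal T\,A_r(\tau_r)\cdots A_1(\tau_1)\,A_0\big\rangle\,d\tau,\]
where $\mathcal T$ puts the factors with larger times to the left. For $r=0$ this is $\langle A_0\rangle$. By Dyson's expansion, $Z\cdot(A_0;A_1,\dots,A_r)$ is the derivative $\partial_{x_1}\cdots\partial_{x_r}$ of $\Tr\big(e^{-\beta(H-\sum x_lA_l)}A_0\big)$ at $x=0$. Hence, for deterministic $A_l$,
\begin{equation}\label{E:deriv}
\frac{\partial}{\partial J_e}\big[Z\cdot(A_0;A_1,\dots,A_r)\big]=Z\cdot(A_0;A_1,\dots,A_r,h_e).
\end{equation}

For almost every $\tau$, the integrand is the trace of a product in which the $A_l$ alternate with powers $\rho^{t_0},\dots,\rho^{t_r}$. The exponents are positive, sum to $1$, and are determined by $\tau/\beta$. By H\"older's inequality for Schatten norms, the integrand is at most $\prod_l\|A_l\|$ in absolute value.

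We also need a refinement. Let $t:=\min\{\frac12,t_0,\dots,t_r\}$. The Araki--Lieb--Thirring inequality \cite{Ara} states that $\Tr(PQP)^p\le\Tr(P^pQ^pP^p)$ for $P,Q\ge0$ and $p\ge1$. Applied with $P=\rho^t$, $Q=V^*V$ and $p=1/(2t)$, it gives
\begin{equation}\label{E:small}
\|V\rho^t\|_{1/t}=\|\rho^tV^*\|_{1/t}\le\|V\|^{1-2t}\langle V^*V\rangle^t.
\end{equation}
So if some $A_l$ has the form $AV$ or $V^*A$, its norm in the H\"older bound can be replaced by $\|A\|\,\|V\|^{1-2t}\langle V^*V\rangle^t$.

The first lemma is a form of Bessel's inequality for the nearly orthogonal family $\{\sigma_k^a\}_{k}$.

\begin{lemma}\label{L:forest}
If $F$ is the edge set of a fixed forest and is nonempty, then $\E\big|(1;(h_e)_{e\in F})\big|\to0$.
\end{lemma}

\begin{proof}
Let $j$ be a leaf of $F$ and $i$ its neighbor. Fix $a$ and a generic $\tau$. For $1\le k\le n$, let $f_k$ be the integrand with $h_{ij}$ replaced by $\sigma_i^a\sigma_k^a$. Then $|f_k|\le C$, and by dominated convergence it is enough to show that $\E|f_j|^2\to0$.

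Put $V:=\frac1n\sum_k\overline{f_k}\,\sigma_k^a$. Then $\|V\|\le C$ and
\[\langle V^*V\rangle\le\frac C{n^2}\sum_{k,l}|G_{kl}|\le C\sqrt{q_n}.\]
By linearity, $\frac1n\sum_k|f_k|^2$ is the integrand with $h_{ij}$ replaced by $\sigma_i^aV$, so by \eqref{E:small} it is at most $Cq_n^{t/2}$. By exchangeability, $f_k$ has the same law as $f_j$ whenever $k$ is not a vertex of $F$. Thus $\E|f_j|^2\le C(\E q_n)^{t/2}\to0$.
\end{proof}

It follows that, in integrating by parts along a forest, one may ignore the dependence of the normalization $Z$ on the couplings.

\begin{lemma}\label{L:ibp}
Let $A_0,\dots,A_r$ be fixed deterministic operators on finitely many sites, let $F$ be a fixed finite set of edges, and let $m_e\ge1$ be integers. Put
\[I:=\E\Big[(A_0;A_1,\dots,A_r)\prod_{e\in F}J_e^{m_e}\Big].\]
\begin{enumerate}[label=(\alph*)]
\item $|I|\le Cn^{-\sum_e\lceil m_e/2\rceil}$.
\item If $F$ is a forest, all $m_e\le2$, and $F_1:=\{e:m_e=1\}$, then
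\[n^{|F|}I=\E\big(A_0;A_1,\dots,A_r,(h_e)_{e\in F_1}\big)+o(1).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y:=(A_0;A_1,\dots,A_r)=(ZY)\cdot Z^{-1}$. By \eqref{E:deriv}, every partial derivative of $Y$ in the variables $J_e$ is a polynomial in Duhamel functions, and so is bounded uniformly in $n$ and $g$. A derivative of order $k$ in the variables $g_e$ is therefore $O(n^{-k/2})$. For a standard Gaussian $g$, integration by parts writes $\E[g^mf(g)]$ as a linear combination of the $\E f^{(k)}(g)$ with $k\le m$ and $k\equiv m\pmod2$. Each odd $m_e$ thus costs at least one derivative, which proves (a).

Since $\E[gf]=\E f'$ and $\E[g^2f]=\E f+\E f''$, in case (b) we have
\[n^{|F|}I=\E\Big[\Big(\prod_{e\in F_1}\frac\partial{\partial J_e}\Big)Y\Big]+O(1/n).\]
The term in which all derivatives fall on $ZY$ is the one in the statement. Every other term is a bounded multiple of $(1;(h_e)_{e\in F'})$ for some nonempty $F'\subseteq F_1$, and Lemma \ref{L:forest} applies.
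\end{proof}

\section{Asymptotic commutativity of distinct spins}\label{S:comm}

Since $\sum_j|J_{ij}|$ is of order $\sqrt n$, the usual Lieb--Robinson bounds say nothing at times of order one. We use analyticity in time instead.

Fix $B>0$ and let $K(t):=(1-\cos Bt)/(\pi Bt^2)$ be the Fej\'er kernel. Define the smoothed spins
\[s_j^a:=\int_\R K(t)\,\sigma_j^a(it)\,dt=\Big(1-\frac{|\delta|}B\Big)_+\sigma_j^a.\]
They are Hermitian and satisfy
\begin{equation}\label{E:fejer}
\|s_j^a\|\le\sqrt3,\qquad\|s_j^a-\sigma_j^a\|_\varphi\le\frac1B\|\delta\sigma_j^a\|_\varphi.
\end{equation}
The kernel $K$ is entire and decays like $t^{-2}$ in horizontal strips. Shifting the contour gives
\begin{equation}\label{E:shift}
s_j^a(z)=\int_\R K(t+iz)\,\sigma_j^a(it)\,dt.
\end{equation}
In particular $\|s_j^a(z)\|_\infty$ is bounded uniformly in $n$, and locally uniformly in $z$. The goal of this section is the following.

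\begin{prop}\label{P:comm}
For all $a,b$ and all $z,w\in\C$, $\ \big\|[s_1^a(z),s_2^b(w)]\big\|_\varphi\to0$.
\end{prop}

We first estimate time derivatives at zero.

\begin{lemma}\label{L:moments}
There is a constant $C$ depending only on $\beta$ such that for every $k\ge1$,
\[\limsup_n\|\delta^k\sigma_1^a\|_\varphi\le(Ck)^k\qquad\text{and}\qquad\big\|[\delta^k\sigma_1^a,\sigma_2^b]\big\|_\varphi\to0.\]
\end{lemma}

\begin{proof}
Call a sequence of edges admissible if each edge contains the site $1$ or meets an earlier edge. Then
\[\delta^k\sigma_1^a=(-1)^k\sum J_{e_1}\cdots J_{e_k}\,[h_{e_k},\dots,[h_{e_1},\sigma_1^a]\dots],\]
summed over admissible sequences. Concatenating two such sequences, we see that $\|\delta^k\sigma_1^a\|_\varphi^2$ is a sum of terms $\E[J_{e_1}\cdots J_{e_{2k}}\langle A\rangle]$ over certain admissible sequences of length $2k$. Here $A$ is deterministic and $\|A\|\le3\cdot6^{2k}$.

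Group the sequences into patterns, two sequences having the same pattern if they differ by a relabeling of the sites other than $1$. Terms with the same pattern are equal, and the number of patterns is bounded in terms of $k$. A pattern with $v$ vertices other than $1$ contains at most $n^v$ sequences. Its graph is connected, so has at least $v$ distinct edges. By Lemma \ref{L:ibp}(a), the pattern contributes $O(1/n)$ unless its graph is a tree and no edge occurs more than twice. In that case, by Lemma \ref{L:ibp}(b), it contributes at most
\[3\cdot6^{2k}\max\{1,3\beta\}^{2k}+o(1).\]
In a tree pattern, each edge either repeats an earlier edge or joins an old vertex to a new one. There are thus at most $(4k)^{2k}$ tree patterns, and the first claim follows.

The same expansion applies to $\|[\delta^k\sigma_1^a,\sigma_2^b]\|_\varphi^2$, but now only sequences that visit the site $2$ contribute. Grouping them up to relabelings that fix both $1$ and $2$, each class has at most $n^{v-1}$ members. By Lemma \ref{L:ibp}(a) the total is $O(1/n)$.
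\end{proof}

\begin{proof}[Proof of Proposition \ref{P:comm}]
Let $\Pi$ be the spectral projection of $\delta$ for $[-2B,2B]$. We claim that for each $t\in\R$,
\begin{equation}\label{E:proj}
\big\|\Pi[\sigma_1^a(it),\sigma_2^b]\big\|_\varphi\to0.
\end{equation}
Choose any unit vectors $\xi_n$ in the range of $\Pi$, and put
\[f_n(t):=\big\langle\xi_n,[\sigma_1^a(it),\sigma_2^b]\big\rangle_\varphi
=\big\langle e^{-it\delta}\xi_n,\sigma_1^a\,e^{-it\delta}\sigma_2^b\big\rangle_\varphi-\big\langle\xi_n,\sigma_2^b\,e^{it\delta}\sigma_1^a\big\rangle_\varphi.\]
Since $e^{it\delta}$ is unitary, \eqref{E:ideal} gives
\[\sup_t|f_n^{(k)}(t)|\le\sqrt3\sum_{l=0}^k\binom kl(2B)^{k-l}\|\delta^l\sigma_2^b\|_\varphi+\sqrt3\,\|\delta^k\sigma_1^a\|_\varphi.\]
By Lemma \ref{L:moments} and the Arzel\`a--Ascoli theorem, every subsequence of $(f_n)$ has a further subsequence converging locally uniformly, with all derivatives, to some $f$. This limit satisfies $\sup|f^{(k)}|\le(C'k)^k$ for $k\ge1$, with $C'$ independent of $k$, so it is real analytic on $\R$. Moreover,
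\[f_n^{(k)}(0)=i^k\big\langle\xi_n,[\delta^k\sigma_1^a,\sigma_2^b]\big\rangle_\varphi\to0\]
for every $k\ge0$. Hence $f=0$. As the $\xi_n$ were arbitrary, \eqref{E:proj} follows.

The smoothed spins have no matrix elements between eigenvectors of $H$ whose energies differ by more than $B$. The commutator in the proposition therefore lies in the range of $\Pi$. By \eqref{E:shift}, its norm is at most
\[\iint|K(t+iz)K(u+iw)|\,\big\|\Pi[\sigma_1^a(i(t-u)),\sigma_2^b]\big\|_\varphi\,dt\,du,\]
which tends to zero by dominated convergence.
\end{proof}

\section{The infrared bound}\label{S:ir}

Alongside $G$, consider the susceptibility matrix and the double commutator matrix
\[X_{ij}:=\sum_a(\sigma_i^a;\sigma_j^a),\qquad D_{ij}:=\sum_a\big\langle[\sigma_i^a,[H,\sigma_j^a]]\big\rangle.\]
Both are real and symmetric. Let $E_k$ and $\rho_k$ be the eigenvalues of $H$ and $\rho$. For Hermitian $A$, let $m_A$ be the measure with mass $\rho_k|A_{kl}|^2$ at $|E_k-E_l|$ for each pair $k,l$. Computing in an eigenbasis of $H$ gives
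\begin{equation}\label{E:spectral}
\begin{gathered}
\langle A^2\rangle=\int dm_A,\qquad(A;A)=\int\frac2\omega\tanh\frac{\beta\omega}2\,dm_A(\omega),\\
\big\langle[A,[H,A]]\big\rangle=\int2\omega\tanh\frac{\beta\omega}2\,dm_A(\omega).
\end{gathered}
\end{equation}
Taking $A=\sum_jv_j\sigma_j^a$ with $v\in\R^n$ shows that $0\le X\le\beta G$ and $D\ge0$. For $M\in\{G,X,D\}$ we can therefore define a positive measure $\mu_n^M$ on $\R$ by
\[\int f\,d\mu_n^M:=\frac1{3n}\E\Tr\big(f(J)M\big).\]
This section is devoted to the following bound.

\begin{thm}\label{T:ir}
Every paramagnetic sequence has a subsequence along which $\mu_n^X$ converges weakly to a measure $\mu^X$ with
\[d\mu^X(\lambda)\le\frac{d\msc(\lambda)}{2-\lambda}.\]
\end{thm}

We will compute the Chebyshev moments of $\mu^X$. The first step is to show that averages over the sites behave like constants of the motion, in the spirit of St\o rmer's quantum de Finetti theorem \cite{Sto}.

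Let $x$ be a noncommutative polynomial with constant coefficients in finitely many symbols $s^a(z)$. Write $x_j$ for its value at site $j$, and $\overline x:=\frac1n\sum_jx_j$. This class of polynomials is closed under adjoints and under complex time translations. Write $A\approx A'$ if $\|A-A'\|_\varphi\to0$. By \eqref{E:ideal}, this relation is preserved by left multiplication by uniformly bounded operators, and by right multiplication by any $x_j$ or $\overline x$. Proposition \ref{P:comm} thus gives $x_1y_2\approx y_2x_1$ for any two such polynomials. By exchangeability, it follows that $x_1\overline y\approx\overline y\,x_1$.

\begin{lemma}\label{L:static}
For $x,y$ as above and $z\in\C$,
\[\overline{xy}\approx\overline{y\,x(-\beta)}\qquad\text{and}\qquad\overline x(z)\approx\overline x.\]
\end{lemma}

\begin{proof}
Let $W:=\overline{xy}-\overline{y\,x(-\beta)}$. By exchangeability and \eqref{E:kms},
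\[\|W\|_\varphi^2=\varphi(W^*x_1y_1)-\varphi\big(W^*y_1x_1(-\beta)\big)=\varphi\big([W^*,x_1]\,y_1\big).\]
This tends to zero because $W^*$ is a site average.

Taking $y=1$ gives $\|(1-e^{-\beta\delta})\overline x\|_\varphi\to0$. The spectral measure of $\delta$ in the vector $\overline x$ is supported in a compact interval that does not depend on $n$. On that interval $|1-e^{z\omega}|\le C|1-e^{-\beta\omega}|$, which gives the second claim.
\end{proof}

For $m\ge0$, consider the Duhamel function of a path of length $m$,
\[\Lambda_{m,n}:=\frac13\sum_a\E\big(\sigma_1^a;h_{12},h_{23},\dots,h_{m,m+1},\sigma_{m+1}^a\big).\]

\begin{lemma}\label{L:path}
There are a subsequence and a probability measure $\nu$ on $[0,\infty)$ such that $\Lambda_{m,n}\to\int x^{m+1}d\nu(x)$ for every $m\ge0$.
\end{lemma}

\begin{proof}
Each $\Lambda_{m,n}$ is bounded in $n$, so we may assume that $\Lambda_{m,n}\to\Lambda_m$ for all $m$. Let $\Lambda^B_{m,n}$ be obtained by replacing every $\sigma_l^a$ in the arguments of the Duhamel function by $s_l^a$. Note that
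\[\sigma_l^a\sigma_{l+1}^a-s_l^as_{l+1}^a=(\sigma_l^a-s_l^a)\sigma_{l+1}^a+s_l^a(\sigma_{l+1}^a-s_{l+1}^a).\]
By \eqref{E:small}, \eqref{E:fejer} and Lemma \ref{L:moments}, the replacement changes the expected integrand by at most $CB^{-2t}$, where $t=t(\tau)>0$ and $C$ does not depend on $B$ or $\tau$. Hence
\begin{equation}\label{E:Blimit}
\lim_{B\to\infty}\sup_n|\Lambda_{m,n}-\Lambda_{m,n}^B|=0.
\end{equation}

Now fix $B$. Let $a_l$ and $\tau_l$ be the spin index and the time of the $l$th edge. Set $a_0=a_{m+1}=a$ and $\tau_0=0$, and let $\tau_{m+1}$ be the time of the last argument. Site $l$ then carries exactly two factors, $s_l^{a_l}(\tau_l)$ and $s_l^{a_{l-1}}(\tau_{l-1})$. By Proposition \ref{P:comm}, we may sort the factors by site at a cost $o(1)$, keeping the time order within each site. By exchangeability, we may then replace each pair by its site average at a cost $O(1/n)$. With $Y^{ab}(\tau,\tau'):=\overline{\mathcal T\,s^a(\tau)s^b(\tau')}$, dominated convergence gives
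\begin{equation}\label{E:sorted}
\Lambda_{m,n}^B=\frac13\sum_{a_0,\dots,a_m}\int\varphi\Big(Y^{a_{m+1}a_m}(\tau_{m+1},\tau_m)\cdots Y^{a_1a_0}(\tau_1,\tau_0)\Big)\,d\tau+o(1).
\end{equation}

If $\tau<\tau'$, the first part of Lemma \ref{L:static} gives $Y^{ab}(\tau,\tau')\approx\overline{s^a(\tau+\beta)s^b(\tau')}$. By the second part, for either order of the times,
\[Y^{ab}(\tau,\tau')\approx\overline{s^a(u/2)\,s^b(-u/2)},\qquad\text{where }u\in(0,\beta),\ u\equiv\tau-\tau'\pmod\beta.\]
Consequently, for every $\tau'\in[0,\beta]$,
\[\int_0^\beta Y^{ab}(\tau,\tau')\,d\tau\approx\chi^{ab}:=\int_0^\beta\overline{s^a(u/2)\,s^b(-u/2)}\,du.\]
Since $s_j^a(u/2)=s_j^a(-u/2)^*$, the $3\times3$ block operator $\chi=(\chi^{ab})$ is positive semidefinite. It is also bounded uniformly in $n$. Integrating out $\tau_{m+1},\tau_m,\dots,\tau_1$ in \eqref{E:sorted}, in this order, we get
\[\Lambda_{m,n}^B=\frac13\sum_a\varphi\big((\chi^{m+1})^{aa}\big)+o(1)=\int x^{m+1}\,d\nu_{n,B}(x)+o(1).\]
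Here $\nu_{n,B}$ is the spectral distribution of $\chi$ in the state $\frac13\Tr\otimes\varphi$. It is a probability measure on $[0,\infty)$ and does not depend on $m$.

By \eqref{E:Blimit}, if $n(B)$ grows fast enough, then the $(m+1)$st moment of $\nu_{n(B),B}$ tends to $\Lambda_m$ as $B\to\infty$, for every $m$. These measures are therefore tight, all powers of $x$ are uniformly integrable, and any weak limit point serves as $\nu$.
\end{proof}

Let $U_m$ be the monic Chebyshev polynomials defined by $\sum_mU_m(\lambda)x^m=(1-\lambda x+x^2)^{-1}$. They are orthonormal in $L^2(\msc)$, and $|U_m|\le m+1$ on $[-2,2]$. Let $P_0$ be the identity matrix, and for $m\ge1$ let
\[(P_m)_{ij}:=\sum J_{i_0i_1}\cdots J_{i_{m-1}i_m},\]
summed over distinct $i_0,\dots,i_m$ with $i_0=i$ and $i_m=j$. The link between Chebyshev polynomials and path sums is well known (see, e.g., \cite{FS}). We need it in the following form.

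\begin{lemma}\label{L:cheb}
For each $m$, $\ \E\|U_m(J)-P_m\|_{H.S.}^2=O(1)$.
\end{lemma}

\begin{proof}
A monomial of $(P_m)_{ij}$ is a product of $m$ distinct couplings, so it is orthogonal to every other monomial of degree at most $m$. It occurs exactly once in $(J^m)_{ij}$. Hence
\[\E\Tr\big(U_m(J)P_m\big)=\E\Tr P_m^2=n^{-m}\,n(n-1)\cdots(n-m)=n+O(1).\]
By \eqref{E:wigner}, $\E\Tr U_m(J)^2=n+O(1)$ as well. Now expand the square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ir}]
Since $0\le X\le\beta G$, we have $\E\|X\|_{H.S.}^2\le\beta^2n^2\,\E q_n=o(n^2)$. Lemma \ref{L:cheb}, exchangeability and Lemma \ref{L:ibp}(b) give
\[\int U_m\,d\mu_n^X=\frac1{3n}\E\Tr(P_mX)+o(1)=\Lambda_{m,n}+o(1).\]
All moments of $\mu_n^X$ thus converge along the subsequence of Lemma \ref{L:path}. Also $\int\lambda^{2k}d\mu_n^X\le\beta\,\E\|J\|^{2k}$. By \eqref{E:wigner}, $\mu_n^X$ converges weakly to a measure $\mu^X$ on $[-2,2]$ of mass at most $\beta$, and
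\[\int x^{m+1}\,d\nu=\int U_m\,d\mu^X\le\beta(m+1)\]
for all $m$. This forces $\nu$ to be supported in $[0,1]$.

For $0\le x\le1$ and $|\lambda|<2$, put $k_x(\lambda):=x/(1-\lambda x+x^2)$. Since $1+x^2\ge2x$, we have $0\le k_x(\lambda)\le(2-\lambda)^{-1}$, and this bound is $\msc$-integrable. The generating function shows that $\int U_mk_x\,d\msc=x^{m+1}$ for $x<1$, and dominated convergence extends this to $x=1$. So $\mu^X$ has the same moments as the measure $\big(\int k_x\,d\nu(x)\big)\msc$. Both live on $[-2,2]$, so they are equal.
\end{proof}

The measure $\nu$ plays the role of the law of the local susceptibility, and the bound on its support is the stability criterion of Bray and Moore \cite{BM}. The function $k_\beta(J)$ is the Thouless--Anderson--Palmer formula for the susceptibility matrix of the classical model, which was established at high temperature in \cite{BSXY}.

\section{Sum rules and order on average}\label{S:sum}

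To use Theorem \ref{T:ir} we must also identify the limit of $\mu_n^D$. The Gibbs state depends on $J$, so the averaged semicircle law is not enough. We need the law at a given site of a given sample, and this comes from the Lipschitz argument of \cite{BuM}.

The measures $\mu_n^G$ are probability measures with $\int\lambda^{2k}d\mu_n^G\le\E\|J\|^{2k}$. Passing to a further subsequence, we may assume that they converge, with all moments, to a probability measure $\mu^G$ on $[-2,2]$. Put $u:=\int\lambda\,d\mu^G$; then $-\frac32u$ is the limiting energy per site.

\begin{lemma}\label{L:D}
For every bounded Lipschitz function $f$, $\ \int f\,d\mu_n^D\to2\hbar^2u\int f\,d\msc$.
\end{lemma}

\begin{proof}
We have $\sum_a[\sigma^a,[\sigma^a,\sigma^b]]=2\hbar^2\sigma^b$ and $[h_{ij},\sigma_i^a+\sigma_j^a]=0$. Therefore
\[D_{ii}=2\hbar^2(JG)_{ii},\qquad D_{ij}=-2\hbar^2J_{ij}G_{ij}\quad(i\ne j).\]
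By the Cauchy--Schwarz inequality, the off-diagonal entries contribute at most $C(\E\,g_{12}^2G_{12}^2)^{1/2}$ to $\int f\,d\mu_n^D$. This tends to zero, since $|G_{12}|\le3$ and $\E G_{12}^2\to0$. The diagonal entries contribute $\frac23\hbar^2\,\E[f(J)_{11}(JG)_{11}]$.

Let $L$ be the Lipschitz constant of $f$. Comparing matrix elements between eigenvectors of $J$ and of $J'$ shows that $\|f(J)-f(J')\|_{H.S.}\le L\|J-J'\|_{H.S.}$. The map $g\mapsto f(J)_{11}$ is thus $L\sqrt{2/n}$-Lipschitz. Its mean is $\frac1n\E\Tr f(J)$, so \eqref{E:gauss} and \eqref{E:wigner} give $f(J)_{11}\to\int f\,d\msc$ in $L^2$.

Since $G\ge0$, we have $(JG)_{11}^2\le G_{11}(JGJ)_{11}$, whose mean is $\frac3n\E\Tr(J^2G)\le9\,\E\|J\|^2$. We may therefore replace $f(J)_{11}$ by its limit. Finally, $\frac13\E(JG)_{11}\to u$.
\end{proof}

Taking $f=1$ shows that $u\ge0$. Define $y\ge0$ by $4y^2=2\hbar^2u$. Since $\hbar\le2$ and $u\le2$,
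\begin{equation}\label{E:uy}
u\ge\frac{y^2}2\qquad\text{and}\qquad y\le\hbar.
\end{equation}
The three measures are linked by the inequality of Falk and Bruch \cite{FB,DLS}, which is also a main tool in \cite{LMRW}. For $b,d>0$, let
\[\Phi(b,d):=\frac{\sqrt{bd}}2\coth\Big(\frac\beta2\sqrt{\frac db}\Big)=\frac1\beta\sum_{k\in\mathbb Z}\Big(\frac1b+\frac{(2\pi k/\beta)^2}d\Big)^{-1}.\]
Extend $\Phi$ continuously by $\Phi(b,0)=b/\beta$ and $\Phi(0,d)=0$. The series shows that $\Phi$ is concave, homogeneous of degree one, and nondecreasing in each variable.

\begin{lemma}\label{L:G}
$d\mu^G(\lambda)\le\Phi\big(\frac1{2-\lambda},4y^2\big)\,d\msc(\lambda)$.
\end{lemma}

\begin{proof}
For every $\omega\ge0$ we have $\Phi\big(\frac2\omega\tanh\frac{\beta\omega}2,\,2\omega\tanh\frac{\beta\omega}2\big)=1$. Let $f\ge0$ be bounded and Lipschitz. Apply \eqref{E:spectral} to $A=\sum_jv_j\sigma_j^a$, where $v$ runs through a real orthonormal eigenbasis of $J$. Weight each term by $f$ of the eigenvalue, sum over $v$ and $a$, and take expectations. Jensen's inequality and homogeneity give
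\[\int f\,d\mu_n^G\le\Phi\Big(\int f\,d\mu_n^X,\int f\,d\mu_n^D\Big).\]
By Theorem \ref{T:ir} and Lemma \ref{L:D},
\[\int f\,d\mu^G\le\Phi\Big(\int\frac{f(\lambda)}{2-\lambda}\,d\msc,\ 4y^2\int f\,d\msc\Big).\]
All three measures here are finite, so the inequality extends by approximation to indicators of Borel sets. Hence $\mu^G$ is absolutely continuous with respect to $\msc$, and the bound on its density follows from Lebesgue's differentiation theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(a)]
If the claim fails, there is a paramagnetic sequence, and all of the above applies. Note that $\int(2-\lambda)^{-1}d\msc=1$. If $y=0$, Lemma \ref{L:G} gives $1\le1/\beta$, which is false under either hypothesis. So $y>0$, and the lemma reads
\[d\mu^G(\lambda)\le\frac y{2\pi}\sqrt{2+\lambda}\,\Big(1+\frac2{e^{2\beta y\sqrt{2-\lambda}}-1}\Big)\,d\lambda\qquad\text{on }[-2,2].\]
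Let $\Theta$ be the total mass of the second term. The inequality $e^t-1\ge t$ gives $\Theta\le1/\beta$. Using $\sqrt{2+\lambda}\le2$ and substituting $k=\sqrt{2-\lambda}$ gives also
\[\Theta\le\frac{4y}\pi\int_0^\infty\frac{k\,dk}{e^{2\beta yk}-1}=\frac\pi{6\beta^2y}.\]

The first sum rule is that $\mu^G$ has mass one. It yields
\begin{equation}\label{E:rule1}
1\le\frac{8y}{3\pi}+\frac1\beta.
\end{equation}
As $y\le\hbar$, this is a contradiction if $\frac1\beta+\frac{8\hbar}{3\pi}<1$.

Suppose instead that $\beta\ge\frac52$. Then \eqref{E:rule1} gives $y\ge\frac{9\pi}{40}>\frac12$. The second sum rule is that $\mu^G$ has mean $u$. Since $\int_{-1}^2(1+\lambda)\sqrt{2+\lambda}\,d\lambda=\frac{116}{15}$, it follows from \eqref{E:uy} that
\[1+\frac{y^2}2\le\int(1+\lambda)_+\,d\mu^G\le\frac{58}{15\pi}\,y+3\Theta\le1.24\,y+\frac\pi{2\beta^2y}.\]
Hence $y-1.24\,y^2+\frac12y^3\le\frac{2\pi}{25}<0.252$. On the other hand,
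\[y-1.24\,y^2+\tfrac12y^3=0.2525+\tfrac12\big(y-\tfrac12\big)\big((y-0.99)^2+0.0299\big)>0.2525.\]
This contradiction completes the proof.
\end{proof}

\section{Concentration and almost sure order}\label{S:conc}

From now on $n$ ranges over all integers. The variable $q_n$ is not expected to concentrate in a glass phase, but the pressure does. Indeed,
\[\Big|\frac{\partial p_n(\varepsilon)}{\partial g_e}\Big|\le\frac{2\beta\|h_e\|}{n^{3/2}},\]
so $g\mapsto p_n(\varepsilon)$ is $6\beta/\sqrt{2n}$-Lipschitz. By \eqref{E:gauss}, for every real $\varepsilon$,
\begin{equation}\label{E:pconc}
\P\big[|p_n(\varepsilon)-\E p_n(\varepsilon)|>t\big]\le2e^{-nt^2/(36\beta^2)}.
\end{equation}
It remains to see that order on average leaves a trace in the pressure. The next lemma is a variant of the principle that long-range order implies symmetry breaking; see Koma and Tasaki \cite{KT}.

\begin{lemma}\label{L:cusp}
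For all $\beta,\varepsilon>0$,
\[\E p_n(\varepsilon)-\E p_n(0)\ge\frac\varepsilon{27}\,\E q_n-\frac{C(1+\beta)}{\sqrt n},\]
where $C$ is universal.
\end{lemma}

\begin{proof}
Let $H_2:=H\otimes1+1\otimes H$ and $\rho_0:=\rho\otimes\rho$. Let $M:=\frac1n\sum_j\sigma_j^3\otimes\sigma_j^3$ be the third component of $R$. Then $\|M\|\le3$ and $\Tr(\rho_0M^2)=q_n/9$. With $\theta:=\pi/12$, set
\[\rho_\pm:=(\cos\theta M\pm\sin\theta M)\,\rho_0\,(\cos\theta M\pm\sin\theta M).\]
Rotating the second copy by $\pi$ about the first axis fixes $H_2$ and $\rho_0$ and changes the sign of $M$. So $\rho_+$ and $\rho_-$ both have trace one, and they have the same energy and the same von Neumann entropy $\Ent$. Their average is
\[\tfrac12(\rho_++\rho_-)=\tfrac12\big(e^{i\theta M}\rho_0e^{-i\theta M}+e^{-i\theta M}\rho_0e^{i\theta M}\big).\]
The entropy of an equal mixture of two states exceeds their mean entropy by an amount between $0$ and $\log2$. It follows that
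\[\Ent(\rho_+)\ge\Ent(\rho_0)-\log2,\qquad\Tr(\rho_+H_2)\le\Tr(\rho_0H_2)+\theta\,\|[M,H_2]\|.\]
Here $\|[M,H_2]\|\le\frac Cn\sum_e|J_e|$, which has mean at most $C\sqrt n$.

The state $\rho_+$ is invariant under rotations of the second copy about the third axis. The first two components of $R$ therefore have mean zero in it, and
\[\Tr(\rho_+R)=\Tr(\rho_0M\sin2\theta M)\ge\tfrac13\Tr(\rho_0M^2)=\frac{q_n}{27}.\]
By the Gibbs variational principle, $np_n(\varepsilon)\ge\Ent(\rho_+)-\beta\Tr(\rho_+H_2)+\varepsilon n\Tr(\rho_+R)$, while $np_n(0)=\Ent(\rho_0)-\beta\Tr(\rho_0H_2)$. Subtract and take expectations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(b) and (c)]
By part (a), there is $c_1>0$ with $\E q_n\ge108c_1$ for large $n$. By Lemma \ref{L:cusp}, there is then $C_1$ such that $\E p_n(\varepsilon)-\E p_n(0)>3c_1\varepsilon$ whenever $\varepsilon\ge C_1/\sqrt n$. Convexity gives $\varepsilon\langle R\rangle_\varepsilon\ge p_n(\varepsilon)-p_n(0)$. Applying \eqref{E:pconc} at $\varepsilon$ and at $0$, with $t=c_1\varepsilon$, we obtain
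\[\P\big[\langle R\rangle_\varepsilon\le c_1\big]\le4e^{-c_1^2n\varepsilon^2/(36\beta^2)}.\]
For $\varepsilon<C_1/\sqrt n$ the bound in (b) is trivial once $C$ is large. Part (c) follows from (b) at $\varepsilon=C\sqrt{\log n/n}$, the Borel--Cantelli lemma, and monotonicity in $\varepsilon$. It holds for any joint law of the couplings at different sizes.
\end{proof}

\section{The high temperature phase}\label{S:high}

At high temperature we estimate averaged partition functions, and then use concentration to transfer the estimates to typical samples. This follows Talagrand's treatment of the classical model \cite{Tal}. All constants in this section are universal.

\begin{lemma}\label{L:annealed}
There are $\beta_0,\varepsilon_0>0$ such that for $\beta\le\beta_0$ and $0\le\varepsilon\le\varepsilon_0$,
\[\E e^{np_n(\varepsilon)}\le Ce^{Cn\varepsilon^2}(\E Z)^2.\]
\end{lemma}

\begin{proof}
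We begin with a standard fact about polymer models (cf.\ \cite{GK}). Given complex weights $w(A)$ on nonempty sets of sites, let $\Xi_L$ be the sum of $\prod w(A)$ over all families of disjoint subsets of $L$. Suppose that
\begin{equation}\label{E:polymer}
\max_i\sum_{A\ni i}|w(A)|e^{|A|}\le1.
\end{equation}
The identity $\Xi_L=\Xi_{L\setminus i}+\sum_{i\in A\subseteq L}w(A)\Xi_{L\setminus A}$ and induction on $|L|$ show that $\Xi_L\neq0$ and $|\Xi_L/\Xi_{L\setminus i}-1|\le1/e$. So $\Xi:=\Xi_{\{1,\dots,n\}}$ has a logarithm which is analytic in the weights and satisfies
\begin{equation}\label{E:logXi}
|\log\Xi|\le n,\qquad\Big|\frac{\partial\log\Xi}{\partial w(A)}\Big|=\Big|\frac{\Xi_{A^c}}\Xi\Big|\le e^{|A|}.
\end{equation}

Let $J'$ be either $J$ itself or an independent copy. Call edges and single sites bonds, and attach to them the operators
\[V_e:=\beta\,(J_e\,h_e\otimes1+J_e'\,1\otimes h_e),\qquad V_j:=\varepsilon\sum_a\sigma_j^a\otimes\sigma_j^a,\]
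where $\varepsilon$ is now complex. Expand $\E\tr\exp(\sum_bV_b)$ as a power series, with $\tr$ the normalized trace. Let $W(\Gamma)$ be the sum of the terms in which exactly the bonds of $\Gamma$ occur; that is,
\[W(\Gamma)=\sum_{\Gamma'\subseteq\Gamma}(-1)^{|\Gamma\setminus\Gamma'|}\,\E\tr\exp\Big(\sum_{b\in\Gamma'}V_b\Big).\]
This factorizes over the connected components of $\Gamma$. Hence $\E\tr\exp(\sum_bV_b)=\Xi$, where $w(A)$ is the sum of $W(\Gamma)$ over connected $\Gamma$ with vertex set $A$.

A term has mean zero unless every edge occurs an even number of times in it. Bounding the other terms by norms, with $\beta\le1$, we see that $|W(\Gamma)|$ is at most a product of one factor $e^{3|\varepsilon|}-1$ for each site bond and one factor
\[\E\cosh\big(3\beta(|J_e|+|J_e'|)\big)-1\le\eta:=C\beta^2/n\]
for each edge. Restricting an edge to occur at least four times improves its factor to $C\eta^2$. Every connected graph has a spanning tree, so Cayley's formula gives
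\[|w(A)|\le e^{3|\varepsilon|k}\,k^{k-2}\eta^{k-1}(1+\eta)^{k^2}\qquad\text{for }|A|=k\ge2.\]
As $(1+\eta)^{k^2}\le C^k$, the left side of \eqref{E:polymer} is at most $C|\varepsilon|+\sum_{k\ge2}(C\beta^2)^{k-1}$ for $|\varepsilon|\le1$. So \eqref{E:polymer} holds for $\beta\le\beta_0$ and $|\varepsilon|\le2\varepsilon_0$, if these constants are small.

Take $J'=J$. Then $\log\Xi$ is analytic in $\varepsilon$ and bounded by $n$. Its derivative at $0$ vanishes, because $\langle R\rangle_0=0$. Cauchy's estimates give
\[\E e^{np_n(\varepsilon)}\le e^{Cn\varepsilon^2}\,\E Z^2\qquad(0\le\varepsilon\le\varepsilon_0).\]

Now set $\varepsilon=0$, and let $w$ and $w'$ be the weights for $J'=J$ and for independent $J'$. Expand each $V_e$ into its two summands, and consider a term in which $\Gamma$ is a tree and each edge occurs exactly twice. If each edge occurs twice in the same copy, the term is the same in both models. If some edge $e$ occurs once in each copy, the trace vanishes. Indeed, rotating all spins of the first copy on one side of $e$ fixes the other factors, and the average of $h_e$ over these rotations is zero.

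So $w-w'$ comes only from terms with a cycle or with an edge occurring at least four times. Such terms carry an extra factor $\eta$, and for small $\beta_0$,
\[\sum_A|w(A)-w'(A)|e^{|A|}\le\sum_{k\ge2}\binom nkC^kk^k\eta^k\le C.\]
Condition \eqref{E:polymer} holds on the segment from $w$ to $w'$, so \eqref{E:logXi} gives $\E Z^2\le C(\E Z)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:high}]
By Lemma \ref{L:annealed} at $\varepsilon=0$ and the Paley--Zygmund inequality, $\P[Z\ge\frac12\E Z]\ge c$. Since $p_n(0)=\frac2n\log Z$, this is compatible with \eqref{E:pconc} only if $\E p_n(0)\ge\frac2n\log\E Z-Cn^{-1/2}$. Jensen's inequality and Lemma \ref{L:annealed} now give
\[\E p_n(\varepsilon)-\E p_n(0)\le C\varepsilon^2+Cn^{-1/2}\qquad(0\le\varepsilon\le\varepsilon_0).\]
Comparing with Lemma \ref{L:cusp} at $\varepsilon=\varepsilon_0n^{-1/4}$ yields $\E G_{12}^2\le\E q_n\le Cn^{-1/4}$.

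Next, $p_n$ is convex and nondecreasing on $[0,\infty)$, so $\varepsilon\langle R\rangle_\varepsilon\le p_n(2\varepsilon)-p_n(0)$. By \eqref{E:pconc} and the Borel--Cantelli lemma, almost surely $\limsup_n\langle R\rangle_\varepsilon\le C\varepsilon$ for all rational $\varepsilon\in(0,\varepsilon_0/2]$. Monotonicity and the bound $\|R\|\le3$ extend this to all $\varepsilon>0$.
\end{proof}

\section{Concluding remarks}\label{S:remarks}

\begin{enumerate}[label=\arabic*.,leftmargin=.25in]
\item For two uncoupled copies, $R$ has thermal mean zero and thermal variance $q_n/3$. Theorem \ref{T:main}(a) therefore says that the overlap does not concentrate, which is the sense in which replica symmetry breaking is proved in \cite{ALR,LMRW}. We make no claim about the finer hierarchical structure found numerically in \cite{KMGP}.

\item The range of temperatures in Theorem \ref{T:main} is explicit, but the constant $c$ is not, because part (a) is proved by contradiction. In particular we have not shown that $c$ stays bounded below as $\beta\to\infty$. Nor have we shown that a single critical temperature separates the two phases.

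\item For $SU(M)$ spins with large $M$, the constant in the double commutator is too large for the two sum rules of Section \ref{S:sum} to give a contradiction. Deciding whether the Sachdev--Ye spin liquid freezes for every finite $M$ will need a further idea.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{ALR} M.~Aizenman, J.~L.~Lebowitz and D.~Ruelle. Some rigorous results on the Sherrington--Kirkpatrick spin glass model. \emph{Comm. Math. Phys.} 112 (1987).
\bibitem{AGZ} G.~Anderson, A.~Guionnet and O.~Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{AGK} E.~R.~Anschuetz, D.~Gamarnik and B.~T.~Kiani. Bounds on the ground state energy of quantum $p$-spin Hamiltonians. arXiv:2404.07231.
\bibitem{Ara} H.~Araki. On an inequality of Lieb and Thirring. \emph{Lett. Math. Phys.} 19 (1990).
\bibitem{Bha} S.~Bhattacharya. Parisi formula for the ground state energy of quantum $p$-spin Hamiltonians. arXiv:2609.20431.
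\bibitem{BM} A.~J.~Bray and M.~A.~Moore. Replica theory of quantum spin glasses. \emph{J. Phys. C} 13 (1980), L655.
\bibitem{BSXY} C.~Brennecke, A.~Schertzer, C.~Xu and H.-T.~Yau. The two point function of the SK model without external field at high temperature. \emph{Probab. Math. Phys.} 5 (2024).
\bibitem{BuM} D.~Buzinski and E.~Meckes. Almost sure convergence in quantum spin glasses. \emph{J. Math. Phys.} 56 (2015).
\bibitem{Cra} N.~Crawford. Thermodynamics and universality for mean field quantum spin glasses. \emph{Comm. Math. Phys.} 274 (2007).
\bibitem{DLS} F.~J.~Dyson, E.~H.~Lieb and B.~Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.} 18 (1978).
\bibitem{vEG} A.~C.~D.~van Enter and R.~B.~Griffiths. The order parameter in a spin glass. \emph{Comm. Math. Phys.} 90 (1983).
\bibitem{FB} H.~Falk and L.~W.~Bruch. Susceptibility and fluctuation. \emph{Phys. Rev.} 180 (1969).
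\bibitem{FS} O.~N.~Feldheim and S.~Sodin. A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{GR} D.~R.~Grempel and M.~J.~Rozenberg. Fluctuations in a quantum random Heisenberg paramagnet. \emph{Phys. Rev. Lett.} 80 (1998).
\bibitem{GK} C.~Gruber and H.~Kunz. General properties of polymer systems. \emph{Comm. Math. Phys.} 22 (1971).
\bibitem{He} Y.~He. Free energy and spectral edge of the SYK model. arXiv:2607.18998.
\bibitem{KMGP} N.~Kavokine, M.~M\"uller, A.~Georges and O.~Parcollet. Exact numerical solution of the fully connected classical and quantum Heisenberg spin glass. \emph{Phys. Rev. Lett.} 133 (2024).
\bibitem{KLS} T.~Kennedy, E.~H.~Lieb and B.~S.~Shastry. Existence of N\'eel order in some spin-$\frac12$ Heisenberg antiferromagnets. \emph{J. Stat. Phys.} 53 (1988).
\bibitem{KT} T.~Koma and H.~Tasaki. Symmetry breaking in Heisenberg antiferromagnets. \emph{Comm. Math. Phys.} 158 (1993).
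\bibitem{Led} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.
\bibitem{LMRW} H.~Leschke, C.~Manai, R.~Ruder and S.~Warzel. Existence of replica-symmetry breaking in quantum glasses. \emph{Phys. Rev. Lett.} 127 (2021).
\bibitem{MW} C.~Manai and S.~Warzel. A Parisi formula for quantum spin glasses. arXiv:2403.06155.
\bibitem{SY} S.~Sachdev and J.~Ye. Gapless spin-fluid ground state in a random quantum Heisenberg magnet. \emph{Phys. Rev. Lett.} 70 (1993).
\bibitem{SWGS} H.~Shackleton, A.~Wietek, A.~Georges and S.~Sachdev. Quantum phase transition at nonzero doping in a random $t$-$J$ model. \emph{Phys. Rev. Lett.} 126 (2021).
\bibitem{Sto} E.~St\o rmer. Symmetric states of infinite tensor products of $C^*$-algebras. \emph{J. Funct. Anal.} 3 (1969).
\bibitem{Tal} M.~Talagrand. \emph{Spin Glasses: A Challenge for Mathematicians}. Springer, 2003.
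\end{thebibliography}

\end{document}
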